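\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage[height=9in,width=6in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Fbar}{\overline{F}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
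\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Boundedness of Zero-Cycles on Cubic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $N$ such that, on any smooth cubic threefold over any field, every zero-cycle of degree at least $N$ is rationally equivalent to an effective one. Thus cubic threefolds have bounded $\CH_0$ in the sense of Voisin, unlike very general quartic threefolds and quartic double solids. In characteristic zero we obtain a similar statement for one-cycles. It follows that a very general complex cubic threefold is a rationally connected variety whose $\CH_0$ is bounded without being universally trivial.

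The proofs combine Bridgeland stability on the Kuznetsov component, Galois descent, and motivic cohomology in weight two.
\end{abstract}
\maketitle

\section{Introduction and results}

A smooth cubic threefold
\[X\colon f(x_0,x_1,x_2,x_3,x_4)=0\]
over an algebraically closed field has $\CH_0(X)=\ZZ$. Over other fields its zero-cycles carry much more information. They enter the conjecture of Cassels and Swinnerton-Dyer, that a cubic hypersurface with a zero-cycle of degree $1$ has a rational point, which Alexeev and Schreieder \cite{AS26} recently proved for surfaces, following \cite{Cor76,Voi25a}. They also obstruct stable rationality: Engel, de Gaay Fortman and Schreieder \cite{EGFS25}, using a criterion from \cite{Voi17}, showed that $\CH_0$ of a very general complex cubic threefold is not universally trivial.

This paper concerns the effectivity of cycles on $X$. We call a cycle class \emph{effective} if it contains an effective cycle. On a curve of genus $g$, every class of degree at least $g$ is effective, by Riemann--Roch. Following \cite[Definition~1.6]{Voi25b}, a smooth projective variety has \emph{bounded $\CH_0$} if there is an integer $N$ such that, over every extension of the base field, every zero-cycle class of degree at least $N$ is effective.

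Bounds of this kind were found for conic bundle surfaces by Colliot-Th\'el\`ene and Coray \cite{CTC79}, for geometrically rational surfaces with a rational point by Colliot-Th\'el\`ene \cite{CT20}, and for all del Pezzo surfaces in characteristic $0$ by Voisin \cite{Voi25a,Voi25b}. In dimension three they can fail. Voisin proved that very general quartic threefolds and quartic double solids have unbounded $\CH_0$ \cite[Theorem~1.11]{Voi25b}. She points out that quartic double solids closely resemble cubic threefolds, and lists even a weak consequence of boundedness as open for the latter \cite[Question~1.2]{Voi25b}. We show that cubic threefolds have bounded $\CH_0$.

The source of the bound is the \emph{Kuznetsov component}
\[\Ku(X)=\{E\in\Db(X) : \Ext^*(\sO_X,E)=\Ext^*(\sO_X(1),E)=0\}.\]
Over $\CC$ this category has a canonical notion of semistable object, which we recall in Section~\ref{S:stability}. Suppose that $X$ is defined over a finitely generated subfield $k\subset\CC$. By a \emph{test field} we mean a field $K$ with $k\subset K\subset\CC$ such that $\CC$ is algebraic over $K$. For questions of effectivity these fields suffice. An object of $\Ku(X_K)$ is called \emph{semistable} if its base change to $\CC$ is. We write $\KK_0$ for the Grothendieck group and $\chi$ for the Euler form. The following is proved in Section~\ref{S:proof_semistable}.

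\begin{restatable}{theorem}{thmsemistable}\label{T:semistable}
Let $X$ be a smooth cubic threefold over a finitely generated subfield $k\subset\CC$.
\begin{enumerate}[label=(\alph*)]
\item\label{ss:a} There is an integer $r$ such that, for every test field $K$, every $\xi\in\KK_0(\Ku(X_K))$ with $-\chi(\xi,\xi)\geq r$ is the class of a semistable object of $\Ku(X_K)$.
\item\label{ss:b} For every polynomial $p$ there are a $k$-scheme $T$ of finite type and a class $\Xi\in\KK_0(X\times T)$ with the following property. For every test field $K$, every class in $\KK_0(X_K)$ with Hilbert polynomial $p$ is the fibre $\Xi_t$ at some $t\in T(K)$.
\end{enumerate}
\end{restatable}

The closest earlier result is due to Li, Lin, Pertusi and Zhao \cite{LLPZ24}. They show that over $\CC$ every non-zero \emph{numerical} class is represented by a semistable object, and they relate the moduli spaces for different classes by forming extensions. We also form extensions, but we work over $K$ and prescribe the class in the Grothendieck group itself. The idea of replacing a zero-cycle by a sheaf of higher rank in order to lower its degree is used for surfaces in \cite{Voi25a}.

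Our main observation is that semistable classes can be added, over $K$, whenever their central charges make an angle smaller than $2\pi/3$. Since this exceeds a right angle, one can \emph{shorten} a long class by adding two classes that are nearly perpendicular to it. The angle comes from the fact that $\Ku(X)$ is fractional Calabi--Yau of dimension $5/3<2$.

Passing from $\KK_0$ back to cycles gives the main result, whose proof is in Section~\ref{S:proof_effective}.

\begin{restatable}{theorem}{thmeffective}\label{T:effective}\;
\begin{enumerate}[label=(\alph*)]
\item\label{eff:a} There is an integer $N\geq1$ such that, for every field $F$ and every smooth cubic threefold $X$ over $F$, every class in $\CH_0(X)$ of degree at least $N$ is effective.
\item\label{eff:b} Let $X$ be a smooth cubic threefold over a field of characteristic $0$. There is an integer $N_1(X)$ such that, for every extension $F$ of that field, every class in $\CH_1(X_F)$ of degree at least $N_1(X)$ is effective.
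\end{enumerate}
\end{restatable}

No rational point is assumed, and part~\ref{eff:a} holds in every characteristic. In Section~\ref{S:proof_consequences} we draw some consequences. The first includes a positive answer to \cite[Question~1.2]{Voi25b} in dimension three.

\begin{restatable}{prop}{propconsequences}\label{P:consequences}
Let $X$ be a smooth cubic threefold over a field $F$.
\begin{enumerate}[label=(\alph*)]
\item\label{con:a} The group $\CH_0(X)$ is generated by the closed points of degree at most $N+2$. In particular, if $X$ has a zero-cycle of degree $1$, then one of these points has degree prime to $3$.
\item\label{con:b} If $F=\CC$ and $X$ is very general, then $\CH_0$ of $X$ is bounded but not universally trivial.
\item\label{con:c} If $F$ is a finite extension of $\QQ_p$, for any prime $p$, then the degree zero subgroup of $\CH_0(X)$ is finite.
\end{enumerate}
\end{restatable}

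We do not obtain a numerical value for $N$, nor do we prove the Cassels--Swinnerton-Dyer conjecture for threefolds. For cubic fourfolds the Calabi--Yau dimension is $2$ and our method gives no bound.

\begin{question}
Does a very general cubic fourfold have bounded $\CH_0$?
\end{question}

\section{Background}

Throughout, $X\subset\PP^4$ is a smooth cubic threefold and $H$ is the hyperplane class, which generates $\Pic(X)$. The classes $H^2$ and $H^3$ are effective of degree $3$. The base field has characteristic $0$ unless we say otherwise.

\subsection{The Kuznetsov component}\label{S:kuznetsov}

There is a semiorthogonal decomposition $\Db(X)=\langle\Ku(X),\sO_X,\sO_X(1)\rangle$, and hence
\begin{equation}\label{E:K0}
\KK_0(X)=\KK_0(\Ku(X))\oplus\ZZ[\sO_X]\oplus\ZZ[\sO_X(1)].
\end{equation}
We write $\pr\colon\Db(X)\to\Ku(X)$ for the left adjoint of the inclusion. The Serre functor $S$ of $\Ku(X)$ has inverse $S^{-1}E=\pr(E(2))[-3]$. Both $\pr$ and $S^{-1}$ commute with extension of the base field, as does the formation of $\Hom$ spaces.

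Let $\sN$ be the numerical Grothendieck group of $\Ku(X_\CC)$. The even rational cohomology of $X_\CC$ is spanned by powers of $H$. By Riemann--Roch, the Hilbert polynomial of $\xi\in\KK_0(X_\CC)$ therefore determines the last two components of $\xi$ in \eqref{E:K0}, as well as the image in $\sN$ of the first. Conversely, these data determine the Hilbert polynomial. The Hilbert polynomials of $\sO_X,\sO_X(1),\sO_X(2)$ are linearly independent, so $\pr(\sO_X(2))$ has non-zero class in $\sN$.

\subsection{Stability conditions}\label{S:stability}

Our reference is \cite{Bri07}. A numerical stability condition on $\Ku(X_\CC)$ consists of a homomorphism $Z\colon\sN\to\CC$ and abelian subcategories $\sP(\phi)$, for $\phi\in\RR$, with $\sP(\phi+1)=\sP(\phi)[1]$. The non-zero objects $E$ of $\sP(\phi)$ are \emph{semistable of phase $\phi$} and satisfy $Z(E)\in\RR_{>0}e^{i\pi\phi}$. There are no non-zero morphisms from $\sP(\phi)$ to $\sP(\psi)$ if $\phi>\psi$. Every non-zero object has a unique Harder--Narasimhan (HN) filtration, with semistable factors of strictly decreasing phases. For an interval $I$, the objects whose HN factors have phases in $I$ form a category $\sP(I)$ that is closed under extensions and direct summands.

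The universal cover of $\GL_2^+(\RR)$ consists of pairs $(M,g)$, where $g\colon\RR\to\RR$ is increasing, $g(\phi+1)=g(\phi)+1$, and $Me^{i\pi\phi}\in\RR_{>0}e^{i\pi g(\phi)}$. It acts by $(Z,\sP)\mapsto(M^{-1}Z,\sP\circ g)$, which does not change the set of semistable objects. A stability condition is \emph{Serre-invariant} if $Z\circ S=MZ$ and $S\sP(\phi)=\sP(g(\phi))$ for some such pair. We use the following known results.

\begin{theorem}\label{T:known}
Let $X$ be a smooth cubic threefold over $\CC$.
\begin{enumerate}[label=(\alph*)]
\item The Serre functor of $\Ku(X)$ satisfies $S^3\simeq[5]$ \textup{\cite{Kuz04}}.
\item The group $\sN$ is free of rank $2$ and the quadratic form $\chi(v,v)$ is negative definite \textup{\cite[Proposition~2.7]{BMMS12}}.
\item There is a Serre-invariant numerical stability condition on $\Ku(X)$ \textup{\cite[Theorem~1.1]{BLMS23}, \cite[Corollary~5.5]{PY22}}.
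\item\label{known:unique} Any two of these lie in the same orbit under the universal cover of $\GL_2^+(\RR)$ \textup{\cite[Theorem~1.1]{FP23}}.
\end{enumerate}
\end{theorem}

We choose a convenient representative of this orbit. The image of $Z$ does not lie in a real line. If it did, all phases of semistable objects would be congruent modulo $\ZZ$, and $S$ would shift them by an integer $j$ with $3j=5$. So $Z$ identifies $\sN$ with a lattice in $\CC$. The matrix by which $S$ acts has cube $-1$, and is thus conjugate in $\GL_2^+(\RR)$ to a rotation. We may assume that it is a rotation. The corresponding function $g$ is then a translation, so
\begin{equation}\label{E:serre}
S\sP(\phi)=\sP(\phi+5/3),\qquad Z(Sv)=e^{5\pi i/3}Z(v).
\end{equation}
We fix this stability condition from now on.

\begin{lemma}\label{L:ext}
Let $A,B\in\Ku(X_\CC)$ be semistable, of phases $\phi_A,\phi_B$.
\begin{enumerate}[label=(\alph*)]
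\item\label{ext:a} We have $\Hom(A,B[j])=0$ unless $0\leq\phi_B+j-\phi_A\leq5/3$.
\item\label{ext:b} If $2/3<\phi_B-\phi_A<1$, then $\sum_j\dim\Hom(A,B[j])=\chi(A,B)$.
\item\label{ext:c} If $0<\phi_A-\phi_B<2/3$, then $\Hom(A,B[1])\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~\ref{ext:a} follows from Serre duality and \eqref{E:serre}. In part~\ref{ext:b} it leaves only $j=0$.

For part~\ref{ext:c}, view $\chi$ through $Z$ as a real bilinear form on $\CC$. It is invariant under a rotation of order $6$, so $\chi(v,w)=\re(c\overline{v}w)$ for some $c\in\CC$. The identity $\chi(v,w)=\chi(w,Sv)$ gives $c=\overline{c}e^{-5\pi i/3}$, and negative definiteness gives $\re(c)<0$. Hence $c=|c|e^{-5\pi i/6}$ and
\[\chi(A,B)=|c|\,|Z(A)|\,|Z(B)|\cos\bigl(\pi(\phi_A-\phi_B+5/6)\bigr)<0.\]
By part~\ref{ext:a}, only $j=1$ and $j=2$ contribute to $\chi(A,B)$, so $j=1$ must contribute.
\end{proof}

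\subsection{Chow groups and Grothendieck groups}\label{S:chow}

Let $X$ be defined over a field $F$ of characteristic $0$, and let $\Fil^i$ be the filtration of $\KK_0(X)$ by codimension of support. Sending a closed point to its structure sheaf gives a homomorphism
\[\kappa\colon\CH_0(X)\to\KK_0(X)\]
with image $\Fil^3$. By Riemann--Roch without denominators \cite[Section~15.3]{Ful98}, the Chern class $(-1)^{i-1}c_i$ induces an isomorphism $\Fil^i/\Fil^{i+1}\to\CH^i(X)$ for $i=1,2$, and
\begin{equation}\label{E:c3}
c_3(\kappa(z))=2z.
\end{equation}
In particular, the image of $\kappa$ consists of the classes for which the rank, $c_1$ and $c_2$ vanish.

The factor $2$ in \eqref{E:c3} matters, because the degree zero part of $\CH_0(X)$ is killed by $2$ if $X$ contains a line. We get around it with the next lemma. It is an instance of the descent theory for $\CH^2$ developed by Colliot-Th\'el\`ene, Raskind and Kahn, see \cite{Kah96,CT15}. We include a proof for our case.

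\begin{lemma}\label{L:chow}\;
\begin{enumerate}[label=(\alph*)]
\item\label{chow:a} For every field extension $F'/F$, the kernel of $\CH^2(X)\to\CH^2(X_{F'})$ is killed by $3$.
\item\label{chow:b} The map $\kappa$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the following properties of motivic cohomology of a smooth $F$-variety $Y$, for which see \cite{Kah96,Kah12}. We have $\HH^3(Y,\ZZ(2))=\HH^1(Y,\sK_2)$ and $\HH^4(Y,\ZZ(2))=\CH^2(Y)$. The map $\HH^i(Y,\ZZ(2))\to\HH^i_\et(Y,\ZZ(2))$ is bijective for $i\leq3$ and injective for $i=4$. With rational coefficients it is always bijective. In the \'etale topology $\ZZ(1)=\mathbb{G}_m[-1]$ and $\ZZ/m(n)=\mu_m^{\otimes n}$.

Consider the map
\[\lambda\colon F^\times\to\HH^3(X,\ZZ(2)),\qquad a\mapsto a\cdot H.\]
We first check that its cokernel is torsion. By a norm argument we may take $F$ algebraically closed for this. Since $X$ is unirational, a positive multiple of the diagonal is rationally equivalent to $\Gamma_1+\Gamma_2$, with $\Gamma_1$ supported on $\{x\}\times X$ and $\Gamma_2$ supported on $X\times D$ for a divisor $D$ \cite{BS83}. On $\HH^3(X,\QQ(2))$, the action of $\Gamma_1$ factors through $\HH^3(F,\QQ(2))=0$. That of $\Gamma_2$ factors through the push-forward from $\HH^1(\widetilde{D},\QQ(1))$, where $\widetilde{D}$ is a desingularization of $D$. The latter group is a sum of copies of $F^\times\otimes\QQ$, and each component of $D$ is linearly equivalent to a multiple of $H$. This proves the assertion.

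Now let $F$ be arbitrary again and write $q\colon X\to\Spec F$. For $\Lambda=\ZZ,\QQ,\QQ/\ZZ$, let $\sC_\Lambda$ be the cone of the map of \'etale complexes
\[(1,H)\colon\Lambda(2)\oplus\Lambda(1)[-2]\to Rq_*\Lambda(2).\]
Since $\HH^3_\et(F,\ZZ(2))=\HH^2_\et(F,\ZZ(1))=0$, we get an exact sequence
\[F^\times\xrightarrow{\lambda}\HH^3(X,\ZZ(2))\to\HH^3(F,\sC_\ZZ)\to\HH^4_\et(F,\ZZ(2))\to\HH^4_\et(X,\ZZ(2))\to\HH^4(F,\sC_\ZZ).\]
Its rational analogue and the previous paragraph show that $\HH^3(F,\sC_\QQ)=0$. By the Lefschetz hyperplane theorem, $\sC_{\QQ/\ZZ}=\tau_{\geq3}Rq_*\QQ/\ZZ(2)$. Therefore
\[\HH^2(F,\sC_{\QQ/\ZZ})=0,\qquad\HH^3(F,\sC_{\QQ/\ZZ})=\HH^3_\et(X_{\Fbar},\QQ/\ZZ(2))^{\Gal(\Fbar/F)}.\]
The coefficient sequence now shows that $\HH^3(F,\sC_\ZZ)=0$, so $\lambda$ is surjective. It also identifies the torsion subgroup of $\HH^4(F,\sC_\ZZ)$ with $\HH^3(F,\sC_{\QQ/\ZZ})$. This torsion subgroup therefore injects into $\HH^4(\Fbar,\sC_\ZZ)$.

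For part~\ref{chow:a}, suppose that $c\in\CH^2(X)$ vanishes over $F'$. By specialization it vanishes over $\Fbar$, and so it is torsion. Its image in $\HH^4(F,\sC_\ZZ)$ is then zero, so its image in $\HH^4_\et(X,\ZZ(2))$ is $q^*u$ for some $u\in\HH^4_\et(F,\ZZ(2))$. If $X$ has a rational point, restriction to that point shows that $u$ comes from $\CH^2(\Spec F)=0$. Hence $c=0$. In general a line section gives a point over an extension of degree $1$ or $3$, and a norm argument gives $3c=0$.

For part~\ref{chow:b} we use the spectral sequence $E_2^{a,b}=\HH^a(X,\sK_{-b})\Rightarrow\KK_{-a-b}(X)$ of \cite[Section~7.5]{Qui73}. The map $\kappa$ is the surjection $E_2^{3,-3}\to E_\infty^{3,-3}=\Fil^3$. The only differentials that can arrive at this position start from $\HH^1(X,\sK_2)$ and from $\HH^0(X,\sK_1)=F^\times$. Elements of $F^\times$ lift to $\KK_1(X)$, so they are permanent cycles. Every element of $\HH^1(X,\sK_2)$ has the form $a\cdot H$, and is represented by the constant $a$ on a smooth hyperplane section $Y$. It lifts to $\KK_1(Y)$, and hence to $\KK_1$ of the category of sheaves supported in codimension at least $1$. So it is a permanent cycle too.
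\end{proof}

\subsection{Cycles in families}\label{S:families}

Let $X$ be defined over a finitely generated field $k\subset\CC$, and let $T$ be a smooth integral $k$-variety with function field $F$. The groups $\KK_0(X_F)$ and $\CH^i(X_F)$ are the direct limits of the corresponding groups of $X\times U$, over the non-empty open subsets $U\subset T$. Thus finitely many subschemes of $X_F$, and finitely many relations among classes, spread out over some $U$, with the subschemes flat over $U$. For a field-valued point $t$ of $U$, restriction to the fibre at $t$ commutes with Chern classes and takes the class of a $U$-flat subscheme to the class of its fibre.

\begin{lemma}\label{L:closed}
For $c\in\CH^2(X\times T)$, the points $t\in T(\CC)$ with $c_t=0$ in $\CH^2(X_\CC)$ are the complex points of a closed $k$-subscheme of $T$.
\end{lemma}
\begin{proof}
The degree of $c_t$ is constant and we may assume that it is zero. Then $c_t$ is homologically trivial. Since $\CH_0(X_\CC)=\ZZ$, the Abel--Jacobi map is a regular isomorphism from the homologically trivial part of $\CH^2(X_\CC)$ to the intermediate Jacobian \cite[Theorem~1]{BS83}, \cite{Mur85}. Our set is therefore a fibre of a morphism from $T_\CC$ to an abelian variety, so it is Zariski-closed. It is stable under $\Aut(\CC/k)$, so it is defined over $k$.
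\end{proof}

\begin{lemma}\label{L:residual}
Let $F$ be a field containing $k$ and let $c\in\CH^i(X_F)$, with $i\in\{2,3\}$. Then $c+mH^i$ is effective for all sufficiently large $m$.
\end{lemma}
\begin{proof}
An integral subscheme $V$ of codimension $i$ is a component of a complete intersection of $X_F$ with $i$ hypersurfaces. If $d$ is the product of their degrees, then $dH^i-[V]$ is effective.
\end{proof}

\section{Semistable objects over non-closed fields}

In this section $X$ is defined over a finitely generated field $k\subset\CC$, and $K$ is a test field. The case $K=\CC$ is allowed.

\subsection{Descent of Harder--Narasimhan filtrations}

Galois descent for stability conditions is treated by Sosna \cite{Sos12}. We need the following variant.

\begin{lemma}\label{L:descent}
For $E\in\Ku(X_K)$, the HN filtration of $E_\CC$ is the base change of a filtration of $E$ in $\Ku(X_K)$.
\end{lemma}
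\begin{proof}
An element $\tau\in\Gal(\CC/K)$ induces a semilinear exact autoequivalence $\tau^*$ of $\Ku(X_\CC)$. It preserves Hilbert polynomials, so it acts trivially on $\sN$. It commutes with $S$, by the formula for $S^{-1}$ in Section~\ref{S:kuznetsov}. Hence $(Z,\tau^*\sP)$ is a Serre-invariant stability condition with the same central charge as $(Z,\sP)$. By Theorem~\ref{T:known}\ref{known:unique} there is an integer $j$ with $\tau^*\sP(\phi)=\sP(\phi+2j)$ for all $\phi$. The non-zero object $\pr(\sO_X(2))$ is fixed by $\tau^*$, and considering its largest HN phase gives $j=0$. So each $\sP(\phi)$ is stable under $\Gal(\CC/K)$.

We may assume $E\neq0$. Let $A\to E_\CC\to B$ be the first step of the HN filtration, with $A\in\sP(\phi)$ and $B\in\sP((-\infty,\phi))$. It comes from a triangle $A_0\to E_L\to B_0$ over a finite Galois extension $L/K$. Pushing forward along $\pi\colon X_L\to X_K$ gives a triangle
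\[\pi_*A_0\xrightarrow{u}E^{\oplus n}\to\pi_*B_0,\qquad n=[L:K].\]
Over $\CC$ its outer terms are direct sums of conjugates of $A$ and $B$, so they lie in $\sP(\phi)$ and $\sP((-\infty,\phi))$ respectively. It follows that $u_\CC$ induces a bijection on $\Hom(P,-)$ for every $P\in\sP(\phi)$, and that every endomorphism of $E^{\oplus n}$ lifts uniquely along $u$ to an endomorphism of $\pi_*A_0$.

In particular, the projector onto the first copy of $E$ lifts to an idempotent. Idempotents split in $\Db(X_K)$, so we get a direct summand $A'$ of $\pi_*A_0$ and a map $A'\to E$. We have $A'_\CC\in\sP(\phi)$, and $\Hom(P,A'_\CC)\to\Hom(P,E_\CC)$ is bijective for all $P\in\sP(\phi)$. These properties characterize $A\to E_\CC$. So the first step descends, and we finish by induction applied to the cone of $A'\to E$.
\end{proof}

\subsection{Adding semistable classes}

Let $\sS_K\subset\KK_0(\Ku(X_K))$ be the set of classes of semistable objects. Shifting by $1$ shows that $\sS_K=-\sS_K$. By Lemma~\ref{L:descent}, the set $\sS_K$ generates the group. The \emph{angle} between two classes with non-zero central charge is the angle in $[0,\pi]$ between their central charges.

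\begin{lemma}\label{L:extension}
Let $A,B\in\Ku(X_K)$ be semistable, with $0<\phi_A-\phi_B<2/3$. There is a triangle $B\to E\to A$ in $\Ku(X_K)$ such that the HN factors $E_j$ of $E$ have phases in $[\phi_B,\phi_A]$, at least one of them has phase in $(\phi_B,\phi_A)$, and
\[\sum_j|Z(E_j)|<|Z(A)|+|Z(B)|.\]
\end{lemma}
\begin{proof}
By Lemma~\ref{L:ext}\ref{ext:c}, the $K$-vector space $\Hom(A,B[1])$ is non-zero. A non-zero element gives a triangle $B\to E\to A$ that does not split over $\CC$. We have $E_\CC\in\sP([\phi_B,\phi_A])$, so
\[Z(E_j)=a_jZ(A)+b_jZ(B),\qquad a_j,b_j\geq0,\qquad\sum_ja_j=\sum_jb_j=1.\]
If some $E_j$ has phase in the open interval, then $a_jb_j>0$ and the triangle inequality gives the strict inequality in the statement.

Suppose there is no such factor, and work over $\CC$. The HN filtration is then a triangle $A'\to E\to B'$, with $A'\in\sP(\phi_A)$, $B'\in\sP(\phi_B)$ and $Z(A')=Z(A)$. Let $C$ be the kernel of the composite $A'\to E\to A$ in the abelian category $\sP(\phi_A)$. The map $C\to E$ factors through $B$, so it is zero. Then $C\to A'$ factors through $B'[-1]$, so it is zero as well, and $C=0$. The cokernel of $A'\to A$ has central charge $0$, so it vanishes too. Thus $A'\to A$ is an isomorphism and the triangle splits, a contradiction.
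\end{proof}

\begin{prop}\label{P:addition}
If $\alpha,\beta\in\sS_K$ make an angle smaller than $2\pi/3$, then $\alpha+\beta\in\sS_K$.
\end{prop}
\begin{proof}
After even shifts, $\alpha$ and $\beta$ are represented by semistable objects with phases in a closed interval $I$ of length less than $2/3$. Consider all finite collections of semistable objects $E_1,\ldots,E_n\in\Ku(X_K)$ with phases in $I$ and $\sum[E_j]=\alpha+\beta$. Since $Z(\sN)$ is a lattice, the quantity $\sum|Z(E_j)|$ takes only finitely many values below any given bound. Choose a collection that minimizes it.

If two of its members had different phases, we could replace them by the HN factors of the extension from Lemma~\ref{L:extension}. These are defined over $K$, have phases in $I$ and have the same total class, so this contradicts minimality. Hence all $E_j$ have the same phase and $\bigoplus E_j$ is semistable.
\end{proof}

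\begin{lemma}\label{L:lattice}
There are $\beta_1,\beta_2\in\sS_K$ whose central charges are perpendicular and do not depend on $K$. Every non-zero element of $\Gamma=\ZZ\beta_1+\ZZ\beta_2$ lies in $\sS_K$.
\end{lemma}
\begin{proof}
Let $B$ be the first HN factor of $\pr(\sO_X(2))$. It is defined over $K$ by Lemma~\ref{L:descent}, and $Z(B)$ does not depend on $K$. The objects $S^{-1}B$ and $S^{-2}B$ are defined over $K$ and semistable, with central charges $e^{\pi i/3}Z(B)$ and $e^{2\pi i/3}Z(B)$. Put $\beta_1=[B]$ and $\beta_2=[S^{-1}B]+[S^{-2}B]$. Then $Z(\beta_2)=i\sqrt{3}\,Z(\beta_1)$, and $\beta_2\in\sS_K$ by Proposition~\ref{P:addition}. Non-zero multiples of $\beta_1$ and $\beta_2$ lie in $\sS_K$, and by the same proposition so does the sum of a non-zero multiple of each.
\end{proof}

\subsection{Cohomology of semistable objects}

The next lemma expresses the boundedness of the family of semistable objects of given class and phase. This is part of the known theory of their moduli spaces (see \cite{LLPZ24}), but it also follows quickly from Lemma~\ref{L:extension}.

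\begin{lemma}\label{L:hombound}
For every $G\in\Ku(X_\CC)$ and $\phi\in\RR$ there is a constant $c$ such that
\[\sum_j\dim\Hom(G,E[j])\leq c\,|Z(E)|\quad\text{for all }E\in\sP(\phi).\]
\end{lemma}
\begin{proof}
Fix $\phi$, and call $G$ \emph{tame} if such a constant exists. Tame objects form a triangulated subcategory, so it is enough to treat semistable $G$. Those with phase in $J=(\phi-1,\phi-2/3)$ are tame by Lemma~\ref{L:ext}\ref{ext:b}. The directions of the lattice $Z(\Gamma)$ in Lemma~\ref{L:lattice} are dense, so we can fix a semistable object $P$ of phase $\psi\in J$.

Define the \emph{height} of $G$ as $|\im(Z(G)\overline{Z(P)})|$. It is an integer multiple of the covolume of $Z(\sN)$, and we argue by induction on it. After a shift, the phase $\theta$ of $G$ satisfies $|\theta-\psi|\leq1/2$. If the height is zero, then $\theta=\psi$ and $G$ is tame.

Otherwise we apply Lemma~\ref{L:extension} to $G$ and $P$, in the order dictated by their phases. Since $P$ is tame, it suffices to show that the HN factors of the extension are tame. Their phases lie between $\psi$ and $\theta$, so their heights add up to the height of $G$. If all of them have smaller height than $G$, we are done. If not, one factor $G_1$ has the same height as $G$ and the others have height zero. By Lemma~\ref{L:extension}, the phase of $G_1$ lies strictly between $\psi$ and $\theta$. It remains to show that $G_1$ is tame, and we repeat the argument with $G_1$.

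If this process does not stop, it produces semistable objects $G_1,G_2,\ldots$ of constant height and with distinct phases $\theta_n$, where $|\theta_n-\psi|\leq1/2$. The $Z(G_n)$ are distinct lattice points, so $|Z(G_n)|\to\infty$. The height equals $|Z(G_n)|\,|Z(P)|\sin(\pi|\theta_n-\psi|)$, so $\theta_n\to\psi$. For large $n$ we have $\theta_n\in J$. Then $G_n$ is tame, and hence so is $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:semistable}}\label{S:proof_semistable}

Here is the statement again.

\thmsemistable*

\begin{proof}
\textbf{Part \ref{ss:a}.} Take $\Gamma=\ZZ\beta_1+\ZZ\beta_2$ as in Lemma~\ref{L:lattice} and put $\rho=|Z(\beta_1)|+|Z(\beta_2)|$. This number does not depend on $K$. Since $-\chi(\xi,\xi)$ is a fixed positive multiple of $|Z(\xi)|^2$, it suffices to show that $\xi\in\sS_K$ whenever $|Z(\xi)|\geq56\rho$. We call such classes \emph{long}.

\emph{Step 1. If $\alpha\in\sS_K$ has $|Z(\alpha)|\geq55\rho$ and $\gamma\in\Gamma$ has $|Z(\gamma)|\leq\rho$, then $\alpha+\gamma\in\sS_K$.}

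Rotate the plane so that $Z(\alpha)$ is real and positive. Every complex number is within distance $\rho$ of $Z(\Gamma)$, so we can write $\gamma=\gamma_1+\gamma_2$ in $\Gamma$ with
\[|Z(\gamma_1)-10\rho i|\leq\rho,\qquad|Z(\gamma_2)+10\rho i|\leq2\rho.\]
Both $\gamma_1$ and $\gamma_2$ are non-zero, so they lie in $\sS_K$. The arguments of their central charges differ from $\pi/2$ and $-\pi/2$, respectively, by at most $\arcsin(1/5)<\pi/12$. Proposition~\ref{P:addition} gives $\alpha+\gamma_1\in\sS_K$. Since $|Z(\gamma_1)|\leq11\rho\leq|Z(\alpha)|/5$, the argument of $Z(\alpha+\gamma_1)$ is smaller than $\pi/12$ in absolute value. The angle between $\alpha+\gamma_1$ and $\gamma_2$ is therefore smaller than $\pi/2+\pi/6=2\pi/3$. A second application of Proposition~\ref{P:addition} gives $\alpha+\gamma\in\sS_K$.

\emph{Step 2. If a coset of $\Gamma$ meets $\sS_K$, then all of its long elements lie in $\sS_K$.}

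Let $\alpha\in\sS_K$. One of $\pm\beta_1$ makes an angle of at most $\pi/2$ with $\alpha$. Adding a large multiple of it, we may assume by Proposition~\ref{P:addition} that $\alpha$ is long. Let $\alpha'\in\alpha+\Gamma$ be long, and join $Z(\alpha)$ to $Z(\alpha')$ by a path in the region $|w|\geq56\rho$.

The map $Z$ is injective on $\alpha+\Gamma$, and the points of $Z(\alpha+\Gamma)$ are the centres of a tiling of $\CC$ by closed rectangles of diameter at most $\rho$. Among the rectangles that meet the path there is a chain of successively touching ones from $Z(\alpha)$ to $Z(\alpha')$. This gives elements $\alpha=\alpha_0,\ldots,\alpha_n=\alpha'$ of the coset with $|Z(\alpha_j)|\geq55\rho$ and $|Z(\alpha_{j+1}-\alpha_j)|\leq\rho$. By Step~1 they all lie in $\sS_K$.

\emph{Step 3. Every coset of $\Gamma$ meets $\sS_K$.}

Let $\alpha,\alpha'\in\sS_K$. For large $n$, the classes $\alpha+n\beta_1$ and $\alpha'+n\beta_1$ are long and make a small angle. They lie in $\sS_K$ by Step~2, and so does their sum. The cosets that meet $\sS_K$ are thus closed under addition, and they are closed under negation. Since $\sS_K$ generates $\KK_0(\Ku(X_K))$, every coset meets it. Together with Step~2 this proves part~\ref{ss:a}.

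\smallskip
\textbf{Part \ref{ss:b}.} Let $\xi\in\KK_0(X_K)$ have Hilbert polynomial $p$. By Section~\ref{S:kuznetsov} there is an integer $n$, depending only on $p$, such that the first component of $\xi+n[\sO_X(2)]$ in \eqref{E:K0} is long. By part~\ref{ss:a},
\[\xi=[E]+a[\sO_X]+b[\sO_X(1)]-n[\sO_X(2)],\]
where $E\in\Ku(X_K)$ is semistable of phase $\phi\in(0,2]$. The numbers $a$, $b$, $Z(E)$ and $\phi$ depend only on $p$.

For $0\leq l\leq4$ we have
\[\HH^j(X_\CC,E_\CC(-l))=\Hom(\pr(\sO_X(l)),E_\CC[j]).\]
These spaces have bounded dimension by Lemma~\ref{L:hombound}. They vanish for $j$ outside a fixed finite range, by Lemma~\ref{L:ext}\ref{ext:a} applied to the HN factors of $\pr(\sO_X(l))$. All these bounds are independent of $K$ and $\xi$. By Beilinson's theorem \cite{Bei78}, the push-forward of $E_\CC$ to $\PP^4_\CC$ is isomorphic to a complex whose term in degree $j$ is
\[\bigoplus_{l=0}^4\HH^{j+l}(X_\CC,E_\CC(-l))\otimes\Omega^l_{\PP^4}(l).\]
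There are finitely many possibilities for the terms, and for each of them the differentials are parametrized by a scheme of finite type. By generic flatness and noetherian induction, the cohomology sheaves of all these complexes form a bounded family.

Consequently the sheaves $\sH^j(E)$ vanish for $j$ outside a fixed finite range, have Hilbert polynomials in a fixed finite set, and are $m$-regular for a fixed $m$. These properties may be checked over $\CC$. There is then a fixed $s$ such that each $\sH^j(E)$ is a quotient of $\sO_{X_K}(-m)^{\oplus s}$ over $K$.

Let $Q$ be the Quot scheme over $k$ of quotients of $\sO_X(-m)^{\oplus s}$ with Hilbert polynomial in this finite set. Let $T$ be a product of copies of $Q$, one for each relevant $j$, with universal quotients $\mathcal{Q}_j$. They are flat over $T$ and $X$ is smooth, so they are perfect complexes on $X\times T$. The class
\[\Xi=\sum_j(-1)^j[\mathcal{Q}_j]+a[\sO]+b[\sO(1)]-n[\sO(2)]\]
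has the required property.
\end{proof}

\section{Effectivity of cycles}

\subsection{Proof of Theorem~\ref{T:effective}}\label{S:proof_effective}

We recall what is to be shown.

\thmeffective*

\begin{proof}
We begin with $X$ over a finitely generated field $k\subset\CC$. The following lemma converts a family of classes in $\KK_0$ into a uniform bound.

\begin{lemma}\label{L:uniform}
Let $T$ be a $k$-scheme of finite type and let $\Xi\in\KK_0(X\times T)$. There is an integer $m\geq1$ such that the following hold for every test field $K$ and every $t\in T(K)$.
\begin{enumerate}[label=(\roman*)]
\item\label{uni:1} The class $-c_2(\Xi_t)+mH^2$ is effective.
\item\label{uni:2} If $z\in\CH_0(X_K)$ and $\kappa(z)=\Xi_t$, then $z+mH^3$ is effective.
\end{enumerate}
\end{lemma}
\begin{proof}
Both properties are preserved when $m$ increases. By noetherian induction we may assume that $T$ is integral, and it suffices to prove the statement over some non-empty open subset. So we may take $T$ smooth. Let $F$ be its function field. Property~\ref{uni:1} follows by applying Lemma~\ref{L:residual} to $-c_2(\Xi_F)$ and spreading out.

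For \ref{uni:2}, consider the points $t\in T(K)$, for all test fields $K$, such that $\Xi_t$ lies in the image of $\kappa$. If their images are not dense in $T$, we shrink $T$ to avoid them. Suppose that they are dense. The Hilbert polynomial is constant on $T$, so $\Xi_F$ has rank $0$ and $c_1(\Xi_F)=0$. At the points under consideration we have $c_2(\Xi_t)=0$. By Lemma~\ref{L:closed}, the class $c_2(\Xi)$ then vanishes on every complex fibre, including the one given by a $k$-embedding $F\subset\CC$. Lemma~\ref{L:chow}\ref{chow:a} gives $c_2(3\Xi_F)=3c_2(\Xi_F)=0$. Hence there is a zero-cycle $y$ on $X_F$ with
\[3\Xi_F=\kappa(y).\]
By Lemma~\ref{L:residual} there are an integer $m\geq1$ and an effective zero-cycle $e$ on $X_F$ with
\[y-c_3(\Xi_F)+mH^3=e\quad\text{in }\CH_0(X_F).\]
After shrinking $T$, the components of $y$ and $e$ extend to finite flat $T$-schemes and both relations hold on $X\times T$.

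Now let $t\in T(K)$ and $\kappa(z)=\Xi_t$. The first relation gives $\kappa(y_t)=\kappa(3z)$, so $y_t=3z$ by Lemma~\ref{L:chow}\ref{chow:b}. By \eqref{E:c3} we have $c_3(\Xi_t)=2z$. The second relation therefore becomes $z+mH^3=e_t$.
\end{proof}

\emph{Test fields.} Apply Theorem~\ref{T:semistable}\ref{ss:b} to the nine polynomials $d_1x+d_0$ with $d_0,d_1\in\{0,1,2\}$. Let $m$ be given by Lemma~\ref{L:uniform} for the disjoint union of the resulting families.

Let $K$ be a test field and let $z\in\CH_0(X_K)$ have degree at least $3m$. Write $z=z'+jH^3$ with $\deg z'\in\{0,1,2\}$, so that $j\geq m$. The Hilbert polynomial of $\kappa(z')$ is the constant $\deg z'$, so $\kappa(z')=\Xi_t$ for some $t\in T(K)$. By Lemma~\ref{L:uniform}\ref{uni:2}, the class $z$ is effective.

Similarly, let $c\in\CH_1(X_K)$ have degree at least $3m$, and write $c=c'+jH^2$ with $\deg c'\in\{0,1,2\}$ and $j\geq m$. Choose $\xi\in\Fil^2$ with $-c_2(\xi)=c'$. Adding a multiple of $\kappa(H^3)$ leaves $c_2$ unchanged, so we can arrange that $\xi$ has one of the nine Hilbert polynomials. By Lemma~\ref{L:uniform}\ref{uni:1}, the class $c$ is effective.

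\smallskip
\emph{All extensions of $k$.} The same bound $3m$ holds over every field $F\supset k$. Indeed, a cycle on $X_F$ comes from a finitely generated extension of $k$, so we may assume that $F$ is finitely generated. Let $K$ be a purely transcendental extension of $F$ in continuum many variables. Its algebraic closure is $k$-isomorphic to $\CC$, so we can view $K$ as a test field. A class on $X_F$ of dimension $0$ or $1$ and of degree at least $3m$ becomes effective over $K$, and hence over a subfield $F(u_1,\ldots,u_n)$. Spreading out over an open subset of $\mathbb{A}^n_F$ and restricting to an $F$-point shows that it is effective over $F$.

\smallskip
\textbf{Part \ref{eff:b}.} A cubic threefold in characteristic $0$ is defined over a finitely generated field, and such a field embeds in $\CC$. So this part follows from what we have just shown.

\smallskip
\textbf{Part \ref{eff:a}.} Let $k$ be the purely transcendental extension of $\QQ$ generated by the $35$ coefficients of a cubic form, and let $N=3m$ be the bound for the generic cubic threefold over $k$. We pass to other cubics by lifting, as is done for the existence of closed points in \cite{Ma21,AS26}.

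Let $X$ be a smooth cubic threefold over an arbitrary field $F$. Let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $F$, that is, $F[[u]]$ or a Cohen ring. Each residue class in $R$ is uncountable, so we can lift the coefficients of an equation of $X$ to elements that are algebraically independent over $\QQ$. We obtain a smooth projective $R$-scheme $\mathcal{X}$ whose generic fibre $\mathcal{X}_\eta$ is a base change of the generic cubic threefold.

The specialization map $\CH_0(\mathcal{X}_\eta)\to\CH_0(X)$ of \cite[Section~20.3]{Ful98} preserves degrees and takes effective classes to effective classes. It is also surjective. To see this, let $P$ be a closed point of $X$ and lift a regular system of parameters of $\sO_{X,P}$ to $\sO_{\mathcal{X},P}$. Since $R$ is henselian, the quotient by these three elements is finite and flat over $R$, with special fibre $P$. Its generic fibre specializes to $[P]$.

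A class of degree at least $N$ on $X$ is thus the specialization of a class of the same degree on $\mathcal{X}_\eta$, and that class is effective.
\end{proof}

\subsection{Proof of Proposition~\ref{P:consequences}}\label{S:proof_consequences}

The statement was the following.

\propconsequences*

\begin{proof}
\textbf{Part \ref{con:a}.} Every class differs by a multiple of $H^3$ from a class of degree $N$, $N+1$ or $N+2$, which is effective. Both that class and $H^3$ are sums of closed points of degree at most $N+2$.

\textbf{Part \ref{con:b}.} Boundedness is Theorem~\ref{T:effective}\ref{eff:a}. By \cite{EGFS25}, a very general complex cubic threefold has no integral decomposition of the diagonal, so its $\CH_0$ is not universally trivial.

\textbf{Part \ref{con:c}.} The field $F$ has finitely many extensions $L$ of degree at most $N+2$. For each of them, $X(L)$ has finitely many R-equivalence classes, by Koll\'ar's theorem on rationally connected varieties over local fields \cite{Kol99}. Since R-equivalent points are rationally equivalent, part~\ref{con:a} shows that $\CH_0(X)$ is finitely generated. Its degree zero subgroup vanishes over $\Fbar$, so it is torsion, and hence finite.
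\end{proof}

\section{Quantitative considerations}

We close with some comments on the constants. The bound in Theorem~\ref{T:semistable}\ref{ss:a} is explicit in terms of the object $B$ from Lemma~\ref{L:lattice}: it is enough that
\[|Z(\xi)|\geq56(1+\sqrt{3})\,|Z(B)|.\]
We have not tried to optimize this. Control is lost in the two noetherian inductions, and mainly in Lemma~\ref{L:uniform}. There the cycle $y$ is obtained from the vanishing of $3c_2(\Xi_F)$. A numerical value for $N$ would require a bound on the complexity of the rational equivalence that expresses this vanishing.

The angle $2\pi/3$ also shows where the method ends. If the Serre functor shifts phases by $s$, the Euler form in Lemma~\ref{L:ext} is proportional to $\cos(\pi(\phi_A-\phi_B+s/2))$, so it stays negative for phase differences up to $(3-s)/2$. Step~1 of the proof of Theorem~\ref{T:semistable} needs this to exceed $1/2$, which means $s<2$. For quartic double solids one has $s=2$, and by \cite[Theorem~1.11]{Voi25b} the analogue of Theorem~\ref{T:effective}\ref{eff:a} is false for them.

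\end{document}
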